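\documentclass[twoside]{amsart}

\usepackage{amsmath,amssymb,amsfonts,amsthm,latexsym}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\git}{/\!\!/}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\End}{\operatorname{End}}
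\newcommand{\Hilb}{\operatorname{Hilb}}
\newcommand{\codim}{\operatorname{codim}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title{On the singularities of the zero fibre of the moment map}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The algebra of regular functions on a linear symplectic quotient inherits good properties from the zero fibre of the complex moment map whenever this fibre has rational singularities. We show that the zero fibre of a symplectic module $W$ of a connected reductive group is a complete intersection with rational singularities as soon as $\dim W/W^H\ge 4\dim H$ for all connected normal subgroups $H$. The constant $4$ is optimal. Conversely, we show that rational singularities force a lower bound on the expected dimension of the quotient. It follows that, with finitely many exceptions in total, the zero fibre for the cotangent lift of an irreducible module $V$ of a simple group $G$ has the expected dimension and rational singularities if and only if $\dim V\ge 2\dim G$. It also follows that there is no $k$ for which $k$-largeness implies rational singularities. The same obstruction shows that the variety of pairs of commuting $n\times n$ matrices does not have rational singularities for $n\ge 21$.
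\end{abstract}

\maketitle

\tableofcontents


\section{Introduction}
\label{sec:Intro}

Let $G$ be a connected complex reductive group with Lie algebra $\g$ and derived group $G'$, and let $(W,\omega)$ be a finite dimensional symplectic $G$-module. The action has the quadratic moment map
\[
    \mu\colon W\to\g^*,\qquad \mu(w)(A):=\tfrac12\,\omega(Aw,w).
\]
Its scheme theoretic zero fibre $N:=\mu^{-1}(0)$ is called the \emph{shell} of $W$, and $N\git G$ is the complex symplectic quotient. We write
\[
    d:=\dim W-2\dim G
\]
for the expected dimension of the quotient. The principal example is the \emph{cotangent lift} $W=V\oplus V^*$ of a $G$-module $V$. In this case $\mu$ is the complexification of the moment map of the unitary representation $V$ of a maximal compact subgroup $K\subset G$.

In \cite{HHS}, Herbig, Herden and Seaton explained a system of constraints observed in the Hilbert series of symplectic quotients. The constraints amount to the functional equation $\Hilb(t^{-1})=t^d\Hilb(t)$, and for a Cohen-Macaulay domain of dimension $d$ they say that the algebra is Gorenstein with a-invariant $-d$. This directs attention to the singularities of the quotient, and from there to those of the shell. Indeed, if $N$ has rational singularities, then so has $N\git G$ by Boutot's theorem \cite{Boutot}, and in particular $N\git G$ is normal and Cohen-Macaulay.

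\begin{definition}
We say that $W$ \emph{has property} (R) if $N$ is a complete intersection of codimension $\dim G$ in $W$ and has rational singularities. (Then $N$ is reduced and normal, and, being a cone, irreducible.)
\end{definition}

We are concerned with the following problem, which is the subject of \cite{HSSrational}.

\begin{question}[\cite{HSSrational}]
\label{MainQuestion}
Which modules have property (R)?
\end{question}

Property (R) has been investigated for tori \cite{HSSsymplectic} and for sums of standard modules of the classical groups \cite{CHS,HSSrational}. It has been established for totally negative quivers \cite{Vernet}, and for the cotangent lift of $p\ge2$ copies of the adjoint module of a semisimple group \cite{HSSrational}, after earlier work in \cite{AizenbudAvni,Budur}. For a fixed semisimple group it holds for ``most'' modules \cite{HSSrational}. Our first aim is a criterion that applies to all groups and all modules and only involves counting dimensions.

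\begin{theorem}
\label{TheoremCriterion}
Assume that each nontrivial connected closed normal subgroup $H$ of $G$ satisfies at least one of the inequalities
\begin{align}
    \label{eq:C1}
    \dim W/W^H&\ge 4\dim H,\\
    \label{eq:C2}
    \dim W/W^H+\dim (W/W^H)^{G'}&>4\dim H.
\end{align}
Then $W$ has property {\rm (R)}.
\end{theorem}

The module $W$ need not be a cotangent lift, and no information about isotropy groups or slice representations is required. The alternative \eqref{eq:C2} matters only if $W$ has nontrivial summands of dimension one.

\begin{corollary}
\label{cor:Simple}
Let $G$ be simple and let $V$ be a $G$-module with $\dim V/V^G\ge 2\dim G$. Then $V\oplus V^*$ has property {\rm (R)}.
\end{corollary}

The hypothesis of Theorem \ref{TheoremCriterion} is also necessary if $G$ is a torus, and for the cotangent lifts of multiples of the standard modules of $\GL_n$, $\SO_n$ and $\Sp_{2n}$; see Section \ref{subsec:Sharp}. In particular, the constants $4$ and $2$ above cannot be lowered.

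The theorem rests on the following inequality of linear algebra.

\begin{proposition}
\label{PropInequality}
Let $W_1,\dots,W_p$ be nontrivial irreducible $G$-modules, and let $\theta_1,\dots,\theta_p$ be positive real numbers such that
\begin{equation}
\label{eq:Hall}
    \sum_{a:\ \h W_a\ne0}\theta_a\dim W_a\ge\dim\h
    \qquad\text{for every ideal }\h\subset\g.
\end{equation}
Given arbitrary linear subspaces $E_a,F_a\subset W_a$, put
\begin{align*}
    \s&:=\{B\in\g\mid BE_a\subset F_a\text{ for all }a\},\\
    \s'&:=\{B\in\g\mid BE_a=0\text{ and }BW_a\subset F_a\text{ for all }a\}.
\end{align*}
Then
\[
    \dim\s+\dim\s'\le\sum_{a=1}^p\theta_a\,(\codim E_a+\dim F_a).
\]
\end{proposition}

We now turn to necessary conditions. If $N$ is a complete intersection of codimension $\dim G$, then its a-invariant is $-d$. By a theorem of Flenner and Watanabe \cite{Flenner,Watanabe}, rational singularities then require $d>0$. The group action forces much more. For a cocharacter $\lambda\colon\C^\times\to G$, let $M(\lambda)$ be the largest weight of $\lambda$ on $W$, and let $\varrho(\lambda)$ be the sum of the positive weights of $\lambda$ on $\g$, counted with multiplicity.

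\begin{theorem}
\label{TheoremObstruction}
If $W$ has property {\rm (R)}, then $d\cdot M(\lambda)>\varrho(\lambda)$ for every nontrivial cocharacter $\lambda$.
\end{theorem}

Together, the two theorems answer Question \ref{MainQuestion} for irreducible modules of simple groups, up to a finite list.

\begin{corollary}
\label{cor:Irreducible}
Consider all pairs $(G,V)$ with $G$ simple and $V$ irreducible. With finitely many exceptions, $V\oplus V^*$ has property {\rm (R)} if and only if $\dim V\ge2\dim G$.
\end{corollary}

The customary hypothesis in the subject is that $V$ be \emph{$k$-large}; we recall the definition in Section \ref{subsec:Large}. If $V$ is $2$-large, then $N$ is a normal complete intersection, and if $V$ is $3$-large, then $N\git G$ has symplectic singularities \cite{HSSsymplectic}. It turns out that no hypothesis of this kind controls the singularities of $N$.

\begin{corollary}
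\label{cor:Large}
Let $k\ge1$ and $n\ge16k$. The $\GL_n$-module $V=\mathfrak{gl}_n\oplus(\C^n)^{k}\oplus(\C^{n*})^{k}$ is $k$-large, but $V\oplus V^*$ does not have property {\rm (R)}.
\end{corollary}

The obstruction also applies to shells that are not complete intersections. The best known of these is the \emph{commuting variety}
\[
    \calC(\g):=\{(X,Y)\in\g\oplus\g\mid[X,Y]=0\},
\]
which we take with its reduced structure.

\begin{theorem}
\label{TheoremCommuting}
Let $\g$ be simple of type
\[
    A_\ell\ (\ell\ge20),\qquad B_\ell\ (\ell\ge12),\qquad C_\ell\ (\ell\ge10),\qquad\text{or}\qquad D_\ell\ (\ell\ge13).
\]
Then neither $\calC(\g)$ nor its normalization has rational singularities. The same holds for $\calC(\mathfrak{gl}_n)$ with $n\ge21$.
\end{theorem}

\begin{remark}
The earlier results closest to Theorem \ref{TheoremCommuting} that we know of are the following. Sethuraman and \v{S}ivic \cite{SethuramanSivic} showed that the jet schemes of the commuting scheme are reducible for large $n$. This does not decide the matter, as that scheme is not a local complete intersection. Scala \cite{Scala} showed that the isospectral Hilbert scheme of $n\ge9$ points on a surface is not log canonical. As far as we recall, an early preprint version of \cite{CharbonnelZaiter} announced that the normalization of $\calC(\g)$ always has rational singularities. By Theorem \ref{TheoremCommuting}, this cannot hold in large rank.
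\end{remark}

We do not obtain a necessary and sufficient condition for all modules. For example, for the modules in Corollary \ref{cor:Large}, our theorems leave the range $2k\le n<16k$ undecided.

The paper is organized as follows. Section \ref{sec:Inequality} contains the proof of Proposition \ref{PropInequality}. In Section \ref{sec:Criterion} we use it to bound the ranks of the quadrics defining the jet schemes of $N$, and deduce Theorem \ref{TheoremCriterion}. Theorem \ref{TheoremObstruction} is proved in Section \ref{sec:Obstruction}, and Theorem \ref{TheoremCommuting} in Section \ref{sec:Commuting}. Section \ref{sec:Calculations} treats examples, including Corollaries \ref{cor:Irreducible} and \ref{cor:Large}.


\section{Proof of Proposition \ref{PropInequality}}
\label{sec:Inequality}

We compare dimensions by taking traces of Casimir operators. This is in the spirit of the index argument of \cite{AVE} and of the lower bounds for the slice rank of a semistable tensor in \cite{Blasiak,Derksen}. When $G$ is not simple, the scalar product on $\g$ has to be chosen with care. We find it by a minimization of the kind familiar from the Brascamp-Lieb inequalities, cf.\ \cite{Barthe}.

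Fix a maximal compact subgroup $K\subset G$ and $K$-invariant hermitian scalar products on the $W_a$. We write $\rho_a\colon\g\to\End(W_a)$ for the action and $\|\cdot\|$ for the Hilbert-Schmidt norm, and we put $n_a:=\dim W_a$ and $r:=\dim\g$. If $h$ is a hermitian scalar product on $\g$ with orthonormal basis $B_1,\dots,B_r$, then
\[
    \tau_a(h):=\sum_{i=1}^r\|\rho_a(B_i)\|^2
\]
is positive and does not depend on the choice of the basis.

\begin{lemma}
\label{lem:Scaling}
Assume \eqref{eq:Hall}, and let $0<c<1$. There is a $K$-invariant hermitian scalar product $h$ on $\g$ such that
\begin{equation}
\label{eq:Scaling}
    c\,h(B,B)\le\sum_a\frac{\theta_an_a}{\tau_a(h)}\,\|\rho_a(B)\|^2\qquad\text{for all }B\in\g.
\end{equation}
\end{lemma}

\begin{proof}
Fix one invariant scalar product $h_0$, and let $\mathcal S$ be the real vector space of $K$-equivariant self-adjoint endomorphisms of $(\g,h_0)$. Define positive semidefinite operators $\beta_a\in\mathcal S$ by $h_0(\beta_aB,B)=\|\rho_a(B)\|^2$. On the closed set of all $Q\in\mathcal S$ with $Q\ge\id$, consider the function
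\[
    \Phi(Q):=\sum_a\theta_an_a\log\tr(Q\beta_a)-c\log\det Q.
\]

We claim that $\Phi$ attains its infimum. Let $Q$ run through a minimizing sequence. Let $q_1\ge\dots\ge q_r\ge q_{r+1}:=1$ be the eigenvalues of $Q$, and choose a corresponding orthonormal basis of eigenvectors. Passing to a subsequence, we may assume that these bases converge to a basis $e_1,\dots,e_r$, and that the set of $i$ with $q_i>q_{i+1}$ is constant. For each such $i$, the span $\h_i$ of $e_1,\dots,e_i$ is a limit of $K$-stable subspaces, hence an ideal. Let $i(a)$ be the least index with $\rho_a(e_{i(a)})\ne0$. There is a $\delta>0$ such that $\tr(Q\beta_a)\ge\delta\,q_{i(a)}$ for all $a$ and almost all terms of the sequence. By \eqref{eq:Hall},
\[
    \sum_a\theta_an_a\log q_{i(a)}
    =\sum_{i=1}^r\log\frac{q_i}{q_{i+1}}\sum_{a:\ \h_iW_a\ne0}\theta_an_a
    \ge\sum_{i=1}^ri\log\frac{q_i}{q_{i+1}}=\log\det Q.
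\]
Hence $\Phi(Q)\ge(1-c)\log\det Q-\text{const}$ along the sequence. As $Q\ge\id$, the sequence is bounded, and the claim follows.

Let $Q$ be a point where the minimum is attained, and put
\[
    D:=\sum_a\frac{\theta_an_a}{\tr(Q\beta_a)}\,\beta_a-c\,Q^{-1}\in\mathcal S.
\]
For positive semidefinite $P\in\mathcal S$, differentiation of $\Phi(Q+\varepsilon P)$ at $\varepsilon=0$ gives $\tr(DP)\ge0$. Taking for $P$ the projection onto the sum of the negative eigenspaces of $D$, we see that $D\ge0$. This is \eqref{eq:Scaling} for $h(B,B'):=h_0(Q^{-1}B,B')$, because $\tau_a(h)=\tr(Q\beta_a)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{PropInequality}]
Let $c$ and $h$ be as in Lemma \ref{lem:Scaling}. Choose an $h$-orthonormal basis $B_1,\dots,B_r$ of $\g$ that contains bases of $\s'$ and of $\s$. The operators $\sum_i\rho_a(B_i)^*\rho_a(B_i)$ and $\sum_i\rho_a(B_i)\rho_a(B_i)^*$ do not depend on the orthonormal basis, so they commute with $K$. By Schur's lemma, both are equal to the scalar $\tau_a(h)/n_a$.

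Let $P_a$ and $P'_a$ be the orthogonal projections of $W_a$ onto $E_a^\perp$ and $F_a$, respectively, and put
\[
    \nu_a(B):=\|\rho_a(B)P_a\|^2+\|P'_a\rho_a(B)\|^2.
\]
By the preceding paragraph,
\begin{equation}
\label{eq:Casimir}
    \sum_{i=1}^r\nu_a(B_i)=\frac{\tau_a(h)}{n_a}\,(\codim E_a+\dim F_a).
\end{equation}
If $B\in\s$, then $\rho_a(B)(\id-P_a)=P_a'\rho_a(B)(\id-P_a)$, and therefore $\nu_a(B)\ge\|\rho_a(B)\|^2$. If $B\in\s'$, then $\nu_a(B)=2\|\rho_a(B)\|^2$. In view of \eqref{eq:Scaling}, the nonnegative number
\[
    \sum_a\frac{\theta_an_a}{\tau_a(h)}\,\nu_a(B_i)
\]
is at least $c$ if $B_i\in\s$, and at least $2c$ if $B_i\in\s'$. Summing over $i$ and using Equation \eqref{eq:Casimir}, we obtain
\[
    c\,(\dim\s+\dim\s')\le\sum_a\theta_a(\codim E_a+\dim F_a).
\]
It remains to let $c$ tend to $1$.
\end{proof}


\section{Proof of Theorem \ref{TheoremCriterion}}
\label{sec:Criterion}

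Throughout this section we assume the hypothesis of Theorem \ref{TheoremCriterion}. It implies that $\g$ acts faithfully on $W$. Write $W=W^G\oplus W_1\oplus\dots\oplus W_p$ with irreducible $W_a$, and let $\rho_a$ be as before. The summands $W_a$ need not be symplectic subspaces.

\begin{lemma}
\label{lem:Half}
Let $E_a,F_a\subset W_a$ be subspaces with $\codim E_a=\dim F_a=j_a$, put $j:=\sum_aj_a$, and define $\s$ as in Proposition \ref{PropInequality}. Then $\dim\s\le j/2$. The inequality is strict if there is a nonzero $A\in\g$ such that, for all $a$, the subspaces $E_a$ and $F_a$ are the kernel and the image of $\rho_a(A)$.
\end{lemma}

\begin{proof}
Put $\theta_a:=1/4$ if $\dim W_a>1$, and $\theta_a:=\theta$ if $\dim W_a=1$, where $1/4\le\theta<1/2$. Let $\h\ne0$ be an ideal, and let $H$ be the identity component of the kernel of the action of $G$ on $W^\h$. Then $\dim H\ge\dim\h$ and $W^H=W^\h$. The summands of dimension one are exactly those fixed by $G'$, so the left hand side of \eqref{eq:Hall} equals
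\[
    \tfrac14\dim W/W^H+(\theta-\tfrac14)\dim(W/W^H)^{G'}.
\]
The dimensions involved take finitely many values. Thus \eqref{eq:C1} and \eqref{eq:C2} show that \eqref{eq:Hall} holds if $\theta$ is sufficiently close to $1/2$.

Let $j'$ be the number of indices $a$ with $\dim W_a=j_a=1$. For these indices $E_a=0$, so we may replace $F_a$ by $0$ without changing $\s$. After this replacement, Proposition \ref{PropInequality} gives
\[
    \dim\s+\dim\s'\le\tfrac12(j-j')+\theta j'\le\tfrac12\,j.
\]
If $j'>0$, the second inequality is strict. If $j'=0$ and $A$ is as in the statement, then nothing has been replaced and $0\ne A\in\s'$.
\end{proof}

For $m\ge1$, let $R_m:=\C[t]/(t^m)$, and let $N_m\subset W\otimes R_m$ be the scheme of $R_m$-valued points of $N$, that is, the jet scheme of order $m-1$. It is defined by the linear system of quadratic forms
\[
    f_A(w):=\text{coefficient of }t^{m-1}\text{ in }\tfrac12\,\omega(Aw,w),\qquad A\in\g\otimes R_m.
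\]
The coefficient of $t^{m-1}$ in $\omega$ is a nondegenerate bilinear form on $W\otimes R_m$. Hence the rank of $f_A$ is
\[
    \rk A:=\dim_\C A(W\otimes R_m).
\]
The next lemma says that few of these quadrics have small rank. Tangent spaces to rank strata are used in a related way in \cite{CohenMoshkovitz}.

\begin{lemma}
\label{lem:Rank}
For all $m,j\ge1$, the set of $A\in\g\otimes R_m$ with $\rk A=j$ has dimension less than $j/2$.
\end{lemma}

\begin{proof}
A nonzero $A$ can be written uniquely as $t^k\tilde A$, where $\tilde A\in\g\otimes R_{m-k}$ has nonzero constant term, and $\rk A=\rk\tilde A$. As $m$ is arbitrary, it suffices to consider elements $A$ whose constant term $A_0$ is nonzero.

The group $\prod_a\GL_{R_m}(W_a\otimes R_m)^2$ acts on $\bigoplus_a\End(W_a)\otimes R_m$ by left and right multiplication. By the Smith normal form, there are finitely many orbits. Let $\Sigma$ be the intersection of $\g\otimes R_m$ with the orbit of $A$. We have to show that $\dim_A\Sigma<\frac12\rk A$.

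Choose bases $(u_{a,k})_k$ of the $W_a$ and write
\[
    \rho_a(A)=g_a\diag\big(t^{e_{a,1}},t^{e_{a,2}},\dots\big)\,\gamma_a^{-1},\qquad 0\le e_{a,k}\le m,
\]
with invertible matrices $g_a,\gamma_a$ over $R_m$. Tangent vectors to the orbit have components of the form $X\rho_a(A)+\rho_a(A)Y$. Consequently, if $B$ lies in the Zariski tangent space $T_A\Sigma$, then
\begin{equation}
\label{eq:Tangent}
    \text{the $(k,l)$ entry of }g_a^{-1}\rho_a(B)\gamma_a\text{ is divisible by }t^{\min(e_{a,k},\,e_{a,l})}.
\end{equation}
For $0\le i<m$, define subspaces of $W_a$ by
\[
    E_a^i:=\gamma_a(0)\,\langle u_{a,l}\mid e_{a,l}>i\rangle,\qquad
    F_a^i:=g_a(0)\,\langle u_{a,k}\mid e_{a,k}\le i\rangle.
\]
Then $\codim E_a^i=\dim F_a^i$. Let $j^i:=\sum_a\dim F_a^i$, and let $\s^i$ be the space of all elements of $\g$ that map $E_a^i$ into $F_a^i$ for all $a$.

If $B=t^iB_i+t^{i+1}B_{i+1}+\cdots$ lies in $T_A\Sigma$, then \eqref{eq:Tangent} shows that $B_i\in\s^i$. Filtering $T_A\Sigma$ by the order in $t$, we get $\dim T_A\Sigma\le\sum_i\dim\s^i$. By Lemma \ref{lem:Half} we have $\dim\s^i\le j^i/2$. For $i=0$ this inequality is strict, since $E_a^0$ and $F_a^0$ are the kernel and the image of $\rho_a(A_0)$. Therefore
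\[
    \dim_A\Sigma<\frac12\sum_{i=0}^{m-1}j^i=\frac12\sum_{a,k}(m-e_{a,k})=\frac12\rk A.\qedhere
\]
\end{proof}

We pass from ranks to jet schemes by the standard device of counting points with Gauss sums; see \cite{Wyss} for its use with moment maps of quivers.

\begin{lemma}
\label{lem:Jets}
For each $m\ge1$, the scheme $N_m$ is irreducible of dimension $m(\dim W-\dim G)$.
\end{lemma}

\begin{proof}
Put $n:=m\dim W$ and $r:=m\dim G$. The linear system $(f_A)$, its rank strata, and the irreducible components of $N_m$ are defined over a finitely generated subring of $\C$. Reduce modulo a sufficiently general maximal ideal of odd residue characteristic. This preserves the dimensions of the rank strata, as well as the number and the dimensions of the geometric irreducible components of $N_m$.

Let $\F_q$ be a finite extension of the residue field, and $\psi$ a nontrivial additive character of $\F_q$. A quadratic form $f$ of rank $j$ on $\F_q^n$ satisfies $|\sum_w\psi(f(w))|=q^{n-j/2}$. Only $A=0$ has rank $0$, and by Lemma \ref{lem:Rank} there are $O(q^{(j-1)/2})$ elements of rank $j\ge1$. Hence, as $q\to\infty$,
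\[
    \#N_m(\F_q)=q^{-r}\sum_{A\in\F_q^r}\,\sum_{w\in\F_q^n}\psi(f_A(w))=q^{n-r}\big(1+O(q^{-1/2})\big).
\]
By the Lang-Weil estimate \cite{LangWeil}, $N_m$ has dimension $n-r$ and exactly one irreducible component of this dimension. Since $N_m$ is defined by $r$ equations in $\C^n$, it has no component of smaller dimension.
\end{proof}

We can now finish the proof. By Lemma \ref{lem:Jets}, $N=N_1$ is an irreducible complete intersection of codimension $\dim G$. The fibres of $N_2\to N$ are the Zariski tangent spaces of $N$, and $\dim N_2=2\dim N$. So $N$ is generically smooth and, being a complete intersection, reduced. Musta\c{t}\u{a}'s theorem \cite[Theorem 0.1]{Mustata} states that a variety which is locally a complete intersection has rational singularities if and only if all of its jet schemes are irreducible. Thus Lemma \ref{lem:Jets} proves Theorem \ref{TheoremCriterion}. Corollary \ref{cor:Simple} is the case in which $H=G$ is the only subgroup to be considered.


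\section{Proof of Theorem \ref{TheoremObstruction}}
\label{sec:Obstruction}

We formulate the argument for a general cone $Z\subset W$, so that it covers commuting varieties as well. Let $\lambda$ be a cocharacter with $M:=M(\lambda)>0$. Let $U\subset G$ be the unipotent subgroup whose Lie algebra is the sum of the negative weight spaces of $\lambda$, and put
\[
    \sigma(t):=t^{M}\lambda(t)^{-1}\in\GL(W).
\]
The weights of $\sigma$ are nonnegative, so $\sigma$ extends to a morphism $\C\to\End(W)$. Together, $\sigma$ and $U$ define an action of a semidirect product $\Gamma=\C^\times\ltimes U$ on $W$.

\begin{lemma}
\label{lem:Pole}
Let $Z\subset W$ be an irreducible closed $G$-stable cone whose general point has finite stabilizer in $\Gamma$. Let $\eta\ne0$ be a $G$-invariant rational form of top degree on $Z$ that is homogeneous of degree $k$ under scalar multiplication. Assume that $\eta$ is regular on a smooth open subset whose complement has codimension at least $2$. If the normalization of $Z$ has rational singularities, then $kM>\varrho(\lambda)$.
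\end{lemma}

\begin{proof}
Choose a smooth irreducible locally closed subvariety $S\subset Z$ through a general point whose tangent space at this point is complementary to that of the $\Gamma$-orbit. Then
\[
    \Psi_0\colon\C^\times\times U\times S\to Z,\qquad\Psi_0(t,u,s):=\sigma(t)\,u\,s
\]
is dominant and generically finite. Let $du$ be an invariant volume form on $U$. In the coordinates $\sigma(t)u$, the form $t^{-1}dt\wedge du$ on $\Gamma$ is left invariant. Since $\eta$ is $U$-invariant and $\sigma(t)^*\eta=t^{kM}\eta$, we have
\[
    \Psi_0^*\eta=t^{kM}\,\frac{dt}{t}\wedge du\wedge\beta
\]
with a nonzero rational form $\beta$ of top degree on $S$.

Now reverse the order of the factors and consider
\[
    \Psi(t,u,s):=u\,\sigma(t)\,s=\Psi_0\big(t,\lambda(t)u\lambda(t)^{-1},s\big).
\]
Conjugation by $\lambda(t)$ multiplies $du$ by $t^{-\varrho(\lambda)}$, so
\begin{equation}
\label{eq:Pole}
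    \Psi^*\eta=t^{kM-\varrho(\lambda)}\,\frac{dt}{t}\wedge du\wedge\beta.
\end{equation}
On the other hand, $\Psi$ extends to a dominant morphism $\C\times U\times S\to Z$.

Let $\tilde Z\to Z$ be a resolution of singularities. The form $\eta$ is a section of the canonical sheaf of the normalization of $Z$. If the normalization has rational singularities, then $\eta$ pulls back to a regular form on $\tilde Z$; see \cite[Theorem 5.10]{KollarMori}. As $\tilde Z\to Z$ is proper and birational, $\Psi$ lifts to $\tilde Z$ at the generic point of the divisor $t=0$. Hence $\Psi^*\eta$ has no pole along this divisor, and Equation \eqref{eq:Pole} gives $kM>\varrho(\lambda)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{TheoremObstruction}]
Assume that $W$ has property (R). At a smooth point $w$ of $N$, the differential of $\mu$ is surjective. The annihilator of its image is the isotropy algebra $\g_w$, so $\g_w=0$. In particular $\lambda$ acts nontrivially on $W$. Since $W\cong W^*$, it follows that $M>0$ and that $-M$ is also a weight.

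Let $\mu_1,\dots,\mu_r$ be the components of $\mu$. On the smooth locus of $N$, let $\eta$ be the residue form, characterized by the condition that $\eta\wedge d\mu_1\wedge\dots\wedge d\mu_r$ be a fixed constant volume form on $W$. It is $G$-invariant and homogeneous of degree $\dim W-2r=d$. As $N$ is normal, Lemma \ref{lem:Pole} gives the result once we know that the general stabilizer in $\Gamma$ is finite.

Suppose that a general point $w\in N$ has infinite stabilizer in $\Gamma$. This stabilizer meets $U$ trivially, so it contains a $U$-conjugate of $\sigma(\C^\times)$. Thus $uw$ lies in the weight space $W(M)$ of $\lambda$ for some $u\in U$. If $\lambda$ is not central, then $\g$ has nonzero elements of positive weight, and they annihilate $W(M)$. This contradicts $\g_w=0$. If $\lambda$ is central, then $U$ is trivial, and we conclude that $N\subset W(M)$. But in this case $\mu$ is $\lambda$-invariant and hence vanishes on $W(-M)\ne0$, which is again a contradiction.
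\end{proof}


\section{Application to commuting varieties}
\label{sec:Commuting}

In this section we prove Theorem \ref{TheoremCommuting}. Let $\g$ be simple of rank $\ell$, let $G$ be the adjoint group, and let $T$ be a maximal torus with Lie algebra $\ft$. We identify $\g^*$ with $\g$ and take $W=\g\oplus\g$. By Richardson's theorem \cite{Richardson}, $\calC:=\calC(\g)$ is irreducible of dimension $\dim\g+\ell$, and the map
\[
    \kappa\colon G/T\times\ft\times\ft\to\calC,\qquad(gT,x,y)\mapsto(gx,gy)
\]
is dominant and generically finite. Let $\Omega:=\Omega_{G/T}\wedge dx\wedge dy$, where $\Omega_{G/T}$ is an invariant volume form on $G/T$. A polynomial on $\ft\oplus\ft$ is called \emph{alternating} if it transforms by the sign character under the diagonal action of the Weyl group.

\begin{lemma}
\label{lem:Alternant}
Let $\Delta\ne0$ be a homogeneous alternating polynomial of degree $b$. There is a rational form $\eta$ on $\calC$ with $\kappa^*\eta=\Delta\,\Omega$. It is $G$-invariant, homogeneous of degree $2\ell+b$, and regular on a smooth open subset whose complement has codimension at least $2$.
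\end{lemma}

\begin{proof}
Let $\calC_1$ and $\calC_2$ be the open subsets of $\calC$ where $X$, respectively $Y$, is a regular element of $\g$. Let $p_1,\dots,p_\ell$ be homogeneous generators of $\C[\g]^G$. By Kostant's theorem \cite{Kostant}, the gradients $\nabla p_j(X)$ form a basis of the centralizer of any regular $X$. Writing $Y=\sum_jc_j\nabla p_j(X)$, we obtain an isomorphism $\calC_1\cong\g_{\mathrm{reg}}\times\C^\ell$.

Let $\pi(x)$ be the product of the positive roots. Up to nonzero constants, the volume form $dX$ on $\g$ pulls back to $\pi(x)^2\,\Omega_{G/T}\wedge dx$, and the determinant of the vectors $\nabla p_j(x)\in\ft$ is $\pi(x)$. With a suitable normalization, we therefore have
\[
    \kappa^*(dX\wedge dc)=\pi(x)\,\Omega.
\]
The polynomial $\Delta\big(x,\sum_jc_j\nabla p_j(x)\big)$ is alternating in $x$ for fixed $c$. So it has the form $\pi(x)\,F(p_1(x),\dots,p_\ell(x),c)$ with a polynomial $F$. The form
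\[
    \eta:=F(p_1(X),\dots,p_\ell(X),c)\,dX\wedge dc
\]
is regular on $\calC_1$ and satisfies $\kappa^*\eta=\Delta\,\Omega$. This equation determines $\eta$ and gives its invariance and its degree. Exchanging the roles of $X$ and $Y$ shows that $\eta$ is regular on $\calC_2$ as well.

It remains to estimate the complement of $\calC_1\cup\calC_2$. The Lie algebra is a finite union of Jordan classes. Such a class $\mathcal J$ is the $G$-saturation of the set of elements $z+e$, where $z$ runs through the semisimple elements whose centralizer is a given Levi subalgebra $\mathfrak l$, and $e$ is a given nilpotent element of $\mathfrak l$. Its dimension is that of any of its orbits plus $\dim\mathfrak z(\mathfrak l)$. The pairs $(X,Y)\in\calC$ with $X\in\mathcal J$ thus form an irreducible set of dimension $\dim\g+\dim\mathfrak z(\mathfrak l)$. If this set has codimension at most $1$ in $\calC$ and $\mathcal J$ is not regular, then $\mathfrak l$ has semisimple rank one and $e=0$. In this case the centralizer of $X$ contains a Cartan subalgebra, so the general point of the set lies in $\calC_2$.
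\end{proof}

The stabilizer in $G$ of a general point of $\calC$ is a torus, and hence meets $U$ trivially. Moreover, $\sigma$ rescales the invariants $p_j(X)$ nontrivially. So the general stabilizer in $\Gamma$ is finite, and Lemmas \ref{lem:Pole} and \ref{lem:Alternant} show that the normalization of $\calC$ does not have rational singularities if
\begin{equation}
\label{eq:CommutingTest}
    2\ell+b\le\varrho(\lambda)/M(\lambda)
\end{equation}
for some $\Delta$ and some nontrivial $\lambda$. For the classical groups, the left hand side can be made to grow like $\ell^{3/2}$, and the right hand side like $\ell^2$.

\begin{proof}[Proof of Theorem \ref{TheoremCommuting}]
We use the standard coordinates on $\ft$ and take
\[
    \Delta:=\det\big(m_k(x_i,y_i)\big)_{i,k},
\]
where the $m_k$ are distinct monomials in two variables, of degrees as small as possible subject to the following rules.

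In type $A_\ell$ we take $\ell+1$ monomials, of degrees $0,1,1,2,2,2,\dots$. Their span is stable under translations. Hence $\Delta$ is invariant under simultaneous translation of the points $(x_i,y_i)$, and its restriction to the subspace $\sum x_i=\sum y_i=0$ is nonzero. In types $B_\ell$ and $C_\ell$ we take $\ell$ monomials of odd degree, and in type $D_\ell$ we take $\ell$ monomials of even degree. In each case $\Delta$ is alternating and nonzero.

In type $A_\ell$, let $\lambda(t)=\diag(t,\dots,t,1,\dots,1)$ with $\lfloor(\ell+1)/2\rfloor$ entries equal to $t$, so that $M(\lambda)=1$. In the other types, let $\lambda=(1,\dots,1)$ in the standard coordinates, so that $M(\lambda)=2$. The following table shows that \eqref{eq:CommutingTest} holds for the smallest rank $\ell_0$ in the theorem; the last two columns refer to $\ell=\ell_0$.
\[
\begin{array}{c|c|c|l|c}
\text{type}&\varrho/M&\ell_0&\hfil 2\ell+b&\varrho/M\\ \hline
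A_\ell&\lfloor(\ell+1)^2/4\rfloor&20&40+(2+6+12+20+30)=110&110\\
B_\ell&\ell^2/2&12&24+(2+12+30)=68&72\\
C_\ell&\ell(\ell+1)/2&10&20+(2+12+20)=54&55\\
D_\ell&\ell(\ell-1)/2&13&26+(6+20+24)=76&78
\end{array}
\]

When $\ell$ is replaced by $\ell+1$, the left hand side of \eqref{eq:CommutingTest} increases by $2+e$, where $e$ is the degree of the new monomial. Counting the monomials of smaller degree gives $e\le\sqrt{2\ell+2}$ in type $A$, and $e\le\sqrt{4\ell+1}$ in the other types. The right hand side increases by at least $(\ell+1)/2$ in type $A$, and by at least $\ell$ otherwise. For $\ell\ge\ell_0$ this exceeds $2+e$, so \eqref{eq:CommutingTest} holds for all $\ell\ge\ell_0$. Finally, $\calC(\mathfrak{gl}_n)=\calC(\mathfrak{sl}_n)\times\C^2$.
\end{proof}

\begin{remark}
For $k\ge n\ge21$, the Quot scheme of length $n$ quotients of $\mathcal O_{\C^2}^{\oplus k}$ does not have rational singularities. Indeed, it carries a principal $\GL_n$-bundle whose points are the commuting pairs together with $k$ vectors generating $\C^n$ as a $\C[X,Y]$-module, and this bundle maps smoothly onto the commuting scheme. See \cite{Stark} for the question of the singularities of these Quot schemes.
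\end{remark}


\section{Sample Calculations}
\label{sec:Calculations}

In this section $W=V\oplus V^*$ is a cotangent lift. We write $V_{(s)}$ for the set of points of $V$ whose isotropy group has dimension $s$. Projecting the incidence variety
\[
    \mathcal I:=\{(A,v)\in\g\times V\mid A\ne0,\ Av=0\}
\]
to $V$, we find
\begin{equation}
\label{eq:Incidence}
    \dim\mathcal I=\max_{s\ge1}\,\big(\dim V_{(s)}+s\big).
\end{equation}

\subsection{Tori and classical groups}
\label{subsec:Sharp}

The fibre of $N\to V$ over a point of $V_{(s)}$ is a vector space of dimension $\dim V-\dim G+s$. If $W$ has property (R), then $N$ is irreducible of dimension $2\dim V-\dim G$. So $V_{(0)}$ is dense, and $\dim\mathcal I<\dim V$ by Equation \eqref{eq:Incidence}. Projecting $\mathcal I$ to $\g$, we conclude that
\begin{equation}
\label{eq:Modular}
    \dim\Sigma<j
\end{equation}
for every subvariety $\Sigma\subset\g\smallsetminus\{0\}$ whose elements have rank at most $j$ on $V$.

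If $G$ is a torus and $H$ a nontrivial subtorus, take $\Sigma=\h\smallsetminus\{0\}$. Then \eqref{eq:Modular} reads $\dim H<\dim V/V^H$, which is exactly \eqref{eq:C2}.

Now let $V$ be the sum of $k$ copies of the standard module of a classical group, and let $\Sigma$ consist of the nonzero matrices of least rank in $\g$. We obtain the following.
\[
\begin{array}{c|c|c|c}
G&\dim\Sigma&j&\text{condition \eqref{eq:Modular}}\\ \hline
\GL_n&2n-1&k&k\ge2n\\
\SO_n&2n-3&2k&k\ge n-1\\
\Sp_{2n}&2n&k&k\ge2n+1
\end{array}
\]
In each line the condition is equivalent to $\dim V\ge2\dim G$. Since no nontrivial connected normal subgroup fixes a nonzero vector, it implies \eqref{eq:C1} for all $H$. Thus the hypothesis of Theorem \ref{TheoremCriterion} is necessary and sufficient in all of these cases. For $\Sp_{2n}$ and $k=2n$, property (R) fails, while $\dim V/\dim G=4n/(2n+1)$ tends to $2$. So the constants in Theorem \ref{TheoremCriterion} and Corollary \ref{cor:Simple} are optimal.

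\subsection{Adjoint modules, tensors and quivers}
\label{subsec:Quivers}

If $G$ is semisimple and $V=\g^{p}$, then $\dim W/W^H=2p\dim H$. We recover the theorem of \cite{HSSrational} that property (R) holds for $p\ge2$.

For $G=\SL_{n_1}\times\dots\times\SL_{n_k}$ and $V=\C^{n_1}\otimes\dots\otimes\C^{n_k}$, property (R) holds as soon as $\prod_in_i\ge2\sum_i(n_i^2-1)$. This includes $(\C^2)^{\otimes k}$ for $k\ge5$ and $(\C^n)^{\otimes3}$ for $n\ge6$.

Next, consider a quiver with at least two loops at each vertex and at least one arrow between any two vertices. Let $V$ be the space of representations with positive dimension vector $(v_i)$, and let $G=(\prod_i\GL_{v_i})/\C^\times$. Let $H$ be a connected normal subgroup with centre of dimension $s$. The loops contribute at least $4(\dim H-s)$ to $\dim W/W^H$, which settles the case $s=0$.

If $s\ge1$, partition the vertices by declaring two of them equivalent when the connected centre of $H$ acts trivially on the arrows joining them. There are at least $s+1$ classes. Hence more than $s$ arrows join different classes, unless the quiver has just two vertices joined by a single arrow. Each such arrow contributes at least $4$ to the left hand side of \eqref{eq:C2}, so \eqref{eq:C2} holds. In the excepted case $s=1$, and \eqref{eq:C1} holds unless $v_1=v_2=1$. This recovers the theorem of Vernet \cite{Vernet}.

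\subsection{Irreducible modules of simple groups}
\label{subsec:Irreducible}

Let $G=\SO_n$ act on the space $V$ of traceless symmetric matrices. The shell consists of the commuting pairs of such matrices, and $d=2(n-1)$. Let $\lambda=(1,\dots,1,0,\dots,0)$ with $k=\lfloor(n-1)/2\rfloor$ entries equal to $1$. Then
\[
    M(\lambda)=2,\qquad\varrho(\lambda)=k(k-1)+k(n-2k)=\lfloor(n-1)^2/4\rfloor.
\]
By Theorem \ref{TheoremObstruction}, property (R) fails for $n\ge17$.

\begin{proof}[Proof of Corollary \ref{cor:Irreducible}]
By Corollary \ref{cor:Simple}, we only need to consider modules with $\dim V<2\dim G$. There are finitely many of these for each group, so we may assume that $G$ is classical of large rank. It is a standard consequence of Weyl's dimension formula (compare the tables in \cite{Luebeck}) that then $V$ is an irreducible constituent of a tensor product of at most two factors, each of which is the standard module or its dual. All of these satisfy $\dim V\le\dim G$, except for the traceless symmetric matrices treated above. If $\dim V\le\dim G$, then $d\le0$, and property (R) fails by Theorem \ref{TheoremObstruction}.
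\end{proof}

Theorem \ref{TheoremObstruction} also decides some of the finitely many remaining cases. For a half-spin module of $\operatorname{Spin}_{16}$ and $\lambda=(2,0,\dots,0)$, we have $d\cdot M(\lambda)=16$ and $\varrho(\lambda)=28$. For the $\SL_9$-module $\bigwedge^3\C^9$ and $\lambda=(8,-1,\dots,-1)$, we have $d\cdot M(\lambda)=48$ and $\varrho(\lambda)=72$. In both cases property (R) fails.

\subsection{Large modules}
\label{subsec:Large}

Following \cite[Definition 2.1]{HSSsymplectic}, a module $V$ is \emph{$k$-large} if
\begin{enumerate}
\item its principal isotropy groups are finite,
\item the complement of the preimage of the principal stratum of $V\git G$ has codimension at least $k$ in $V$, and
\item $\codim V_{(s)}\ge s+k$ for all $s\ge1$.
\end{enumerate}

\begin{proof}[Proof of Corollary \ref{cor:Large}]
A point of $V$ consists of a matrix $X$ together with $k$ vectors and $k$ covectors. Suppose that the vectors generate $\C^n$, and the covectors generate $\C^{n*}$, under the action of $X$. Then the isotropy group is trivial, and the orbit is closed by the Hilbert-Mumford criterion. If the vectors do not generate, they lie in an $X$-stable subspace of some codimension $c\ge1$. For a fixed subspace this imposes $c(n-c)+kc$ conditions, and the subspace depends on $c(n-c)$ parameters. So this locus has codimension at least $k$. The same applies to the covectors, and (1) and (2) follow.

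To verify (3), divide the nonzero $A\in\mathfrak{gl}_n$ into finitely many families by fixing the sizes of the Jordan blocks belonging to each eigenvalue and letting only the nonzero eigenvalues vary. Let $\Sigma$ be such a family, consisting of matrices of rank $j\ge1$ whose conjugacy classes have dimension $o$. There are at most $j$ nonzero eigenvalues, so $\dim\Sigma\le o+j$. The rank of $A\in\Sigma$ on $V$ is $o+2kj$. Hence
\[
    \dim\mathcal I\le\dim V-(2k-1)\le\dim V-k,
\]
and (3) follows from Equation \eqref{eq:Incidence}.

Finally, $d=4kn$. For $\lambda(t)=\diag(t,\dots,t,1,\dots,1)$ with $\lfloor n/2\rfloor$ entries equal to $t$, we have $M(\lambda)=1$ and $\varrho(\lambda)=\lfloor n^2/4\rfloor$. If $n\ge16k$, then $d\cdot M(\lambda)\le\varrho(\lambda)$, and property (R) fails by Theorem \ref{TheoremObstruction}.
\end{proof}

The shell in this example is the variety of solutions of the complex ADHM equation of rank $2k$ and charge $n$.


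\end{document}
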